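# Global Existence and Round Singularities for the Willmore Flow in Riemannian Three-Manifolds

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove that in every Riemannian three-manifold of bounded geometry, the $L^2$ gradient flow of $\int|A^\circ|^2d\mu$ exists for all time if the initial closed surface satisfies $\int|A^\circ|^2d\mu\le 8\pi$. There is no hypothesis on the area, the topology of the surface or the sign of the ambient curvature. For the flows of $\int|H|^2d\mu$ and $\int|A|^2d\mu$, the only finite time singularity below this level is a round point, and its rate is given by the scalar curvature. The flow of $\int|A^\circ|^2d\mu$ can form round points only at infinite time, at a rate given by the Cotton tensor. As a consequence, the convergence theorem of Kuwert and Schätzle holds in a closed simply connected three-manifold if and only if the manifold is conformal to the round sphere.

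## Introduction

Kuwert and Schätzle developed the theory of the euclidean Willmore flow in three steps. They bounded the lifespan by the concentration of curvature [KS02], and they showed that blow-ups are Willmore surfaces [KS01]. They then proved that every sphere in $\mathbb R^3$ with $\int|A^\circ|^2d\mu\le8\pi$ flows smoothly to a round sphere [KS04]. Blatt [Bl] showed that this last theorem fails for any larger constant.

Link [L] carried the first two steps over to Riemannian manifolds of bounded geometry, assuming in the second that the area stays bounded. Concentration-compactness results were also obtained by Metzger, Wheeler and Wheeler [MWW]. Magni [Ma] proved long time existence for the flow of $\int|A|^2d\mu$ under conditions on both the initial surface and the target.

The purpose of this paper is the third step. Two difficulties arise in a curved target. The area may grow without bound, and the surface may collapse to a point, so that the blow-up is a round sphere. In $\mathbb R^n$ compact blow-ups are impossible [CFS]. We determine when and how fast this collapse takes place.

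Let $(M^3,g)$ have bounded geometry and let $\Sigma$ be a closed connected surface. For an immersion $f:\Sigma\to M$, let $K(T\Sigma)$ be the sectional curvature of its tangent planes. For $\sigma\in[0,2]$ put
$$\mathcal W_\circ(f)=\int_\Sigma|A^\circ|^2d\mu,\qquad \mathcal W_\sigma(f)=\mathcal W_\circ(f)-\sigma\int_\Sigma K(T\Sigma)\,d\mu .$$
Up to topological constants, $\sigma=0,1,2$ give the three Willmore functionals $\mathcal W_\circ$, $\frac12\int|A|^2d\mu$ and $\frac12\int|H|^2d\mu$. The first is conformally invariant, and the last is the one treated in [L]. A *$\sigma$-flow* is a maximal smooth solution $f:\Sigma\times[0,T)\to M$ of
$$\partial_tf=-G,\qquad G=\operatorname{grad}_{L^2}\mathcal W_\sigma .$$
We write $a=\mu(\Sigma)$ for the area and $r=\sqrt{a/4\pi}$.

**Definition.** A sequence of immersions $f_j$ is *asymptotically round* if $r_j\to0$ and, in normal coordinates at suitable points $q_j$, each $f_j$ is a diffeomorphism onto a radial graph
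$$\{r_j(1+u_j(\omega))\omega:\ \omega\in S^2\},\qquad u_j\to0\text{ in }C^\infty(S^2).$$
A flow *becomes round* if $f(\cdot,t_j)$ is asymptotically round for every sequence $t_j\nearrow T$. It *shrinks to the round point* $p$ if moreover $f(\Sigma,t)\to p$.

A statement holds for *all small round spheres near* $p$ if, for each asymptotically round sequence with $q_j\to p$, it holds for all large $j$. It then holds on a $C^\infty$ neighbourhood of every sufficiently small geodesic sphere about $p$.

**Theorem 1** (Global existence). *Every $0$-flow with $\mathcal W_\circ(f_0)\le8\pi$ exists for all time. If $M$ is closed, one of the following holds.*

*(a) For some $t_j\to\infty$, the immersions $f(\cdot,t_j)$ converge smoothly after reparametrization to a critical point of $\mathcal W_\circ$.*

*(b) The flow becomes round as $t\to\infty$.*

*(c) The curvature stays bounded, $a(t)\to\infty$, and $M$ contains a complete noncompact totally umbilic immersed surface.*

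**Remark.** Case (c) occurs. In a flat three-torus, the product of a circle of large radius $R$ with a closed geodesic evolves by $R(t)^4=R(0)^4+2t$. In particular, the area bound assumed in [L] is not automatic.

The next theorem has no energy hypothesis.

**Theorem 2** (Finite time singularities). *Let $f$ be a $\sigma$-flow with $T<\infty$. Then one of the following holds.*

*(a) Some blow-up is a complete Willmore surface in $\mathbb R^3$ with $\int|A^\circ|^2d\mu\ge8\pi$. In particular $\limsup_{t\to T}\mathcal W_\circ\ge8\pi$.*

*(b) We have $\sigma>0$, and the flow shrinks to a round point $p$ with*
$$\lim_{t\to T}\frac{a(t)}{T-t}=-\frac{8\pi\sigma}{3}\operatorname{Scal}(p).$$
*In particular $\operatorname{Scal}(p)\le0$.*

*Conversely, if $\sigma>0$ and $\operatorname{Scal}(p)<0$, then all small round spheres near $p$ shrink to round points in finite time.*

For $\sigma=0$ the role of the scalar curvature passes to the Cotton–York tensor $Y$, normalized in Section 1.1.

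**Theorem 3** (Singularities at infinity). *Let $\sigma=0$.*

*(i) If $Y(p)\neq0$, then each of the small round spheres near $p$ shrinks to a round point $q$ as $t\to\infty$, and*
$$\lim_{t\to\infty}t\,a(t)=\frac{30\pi}{|Y(q)|^2}.$$

*(ii) If $M$ is locally conformally flat, then all small round spheres near any point converge smoothly to totally umbilic spheres of positive area.*

**Corollary 4.**

*(i) Let $M$ be closed. For a residual set of metrics, every $0$-flow with $\mathcal W_\circ(f_0)\le8\pi$ either has bounded area and curvature and subconverges to a critical point, or shrinks to a round point at the rate in Theorem 3(i).*

*(ii) Let $M$ be closed and simply connected. If $M$ is conformal to the round $S^3$, then the $0$-flow of every sphere with $\mathcal W_\circ\le8\pi$ converges smoothly to a totally umbilic sphere. Otherwise there are spheres of arbitrarily small energy whose $0$-flow collapses to a point.*

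*(iii) In hyperbolic space $\mathbb H^3$, every $\sigma$-flow with $\sigma>0$ and $\mathcal W_\sigma(f_0)\le8\pi$ shrinks to a round point in finite time, with $a(t)/(T-t)\to16\pi\sigma$.*

For $\sigma=2$, part (iii) covers all spheres with $\frac14\int|H|^2d\mu\le8\pi$.

Chapter 1 fixes the notation and lists the known results we use. In Chapter 2 we construct a blow-up without an area bound and classify it below $8\pi$. The classification follows the strategy of [KS04], with Huber's theorem supplying the missing bound on the mean curvature.

Chapter 3 contains the main new ingredient, an evolution law for the area of a nearly round sphere with errors controlled by the dissipation. That the scalar curvature governs small Willmore spheres is known in the stationary problem [Mo], [LM]. Area estimates for the euclidean flow near spheres are due to Kuwert and Scheuer [KSc], and round points for a locally constrained euclidean flow were found by McCoy and Wheeler [MW].

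The theorems are proved in Chapter 4. The appendix treats generic metrics, in analogy with the work of Bangert and Kuwert [BK] on totally geodesic surfaces. Our results are confined to codimension one, and we do not classify the singularities in Theorem 2(a).

## 1 Foundations

### 1.1 Notation and conventions

Bounded geometry means that $M$ is complete, its injectivity radius is positive, and the curvature tensor $R$ and all its derivatives are bounded. These bounds persist when $g$ is multiplied by a constant $\ge1$.

The mean curvature vector is $H=\operatorname{tr}A$, and $\|G\|$ denotes the $L^2$ norm. We measure curvature by
$$\Lambda(t)=\max_\Sigma\sum_{k=0}^3|\nabla^kA|^{1/(k+1)},$$
which equals $\sqrt2$ on the unit sphere of $\mathbb R^3$.

The Schouten tensor is $P=\operatorname{Ric}-\frac14\operatorname{Scal}\,g$. In an oriented orthonormal frame we define $Y$ by
$$D_kP_{ij}-D_iP_{kj}=\varepsilon_{kil}Y_{lj}.$$
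The tensor $Y$ is symmetric and tracefree, and $|Y|$ does not depend on the orientation. It vanishes identically if and only if $M$ is locally conformally flat.

### 1.2 Basic facts

The Gauss equation and the Gauss–Bonnet theorem give
$$\mathcal W_\sigma=\Big(1-\frac\sigma2\Big)\mathcal W_\circ+\frac\sigma4\int_\Sigma|H|^2d\mu-2\pi\sigma\chi(\Sigma)\ge-8\pi .$$
Along the flow we therefore have
$$\mathcal W_\sigma'=-\|G\|^2,\qquad \int_0^T\|G\|^2dt\le \mathcal W_\sigma(f_0)+8\pi,\qquad a'=\int_\Sigma\langle G,H\rangle\,d\mu. \tag{1.1}$$
The gradient has the form
$$G=\Delta H+|A^\circ|^2H+R*A+DR*1,$$
where $*$ denotes contractions with coefficients depending on the tangent plane. The flow is invariant under $g\mapsto\lambda^{-2}g$, $t\mapsto\lambda^{-4}t$.

We use three standard facts.

**(P1) Interior estimates.** If $\Lambda\le L$ on $[t_0-\tau,t_0]$, then every $|\nabla^kA|$ is bounded on $[t_0-\tau/2,t_0]$ in terms of $k,L,\tau$ and the ambient bounds.

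Indeed, $G$ and $\nabla G$ are bounded. On parabolic neighbourhoods of uniform size, the flow is therefore the graph of a function $u$ with bounded spatial $C^5$ norm, solving
$$u_t+a^{ijkl}(x,u,Du)\,u_{ijkl}=b(x,u,Du,D^2u,D^3u).$$
By interpolation $D^3u$ is Hölder continuous in time, and the interior Schauder estimates apply.

**(P2) Continuation and continuous dependence.** If $T<\infty$, then $\Lambda$ is unbounded. This follows from (P1) and short time existence, as in [KS02], [L]. On compact time intervals, solutions depend continuously in $C^\infty$ on the initial immersion and the ambient metric.

**(P3) Compactness.** Suppose pointed complete immersions have uniform bounds on all $|\nabla^kA|$, and their pointed targets converge smoothly. Then a subsequence converges smoothly on intrinsic balls to a complete connected immersion. Small intrinsic balls have area comparable to euclidean discs. For closed connected surfaces, the limit is closed exactly when the areas stay bounded, and the convergence is then global.

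We also quote three results on surfaces in $\mathbb R^3$.

**(E1)** A closed surface has $\frac14\int|H|^2d\mu\ge4\pi$, and $\frac14\int|H|^2d\mu\ge8\pi$ if it is not embedded [LY]. A Willmore sphere with $\frac14\int|H|^2d\mu\le8\pi$ is round [Br].

**(E2)** If the negative part of the Gauss curvature $K_\Sigma$ of a complete surface is integrable, then $K_\Sigma$ is integrable, and the surface is a closed surface $\overline\Sigma$ with finitely many punctures [Hu].

If the surface is immersed with $\int|A|^2d\mu<\infty$, then it is proper and its ends have integer multiplicities $m_i\ge1$. Its density at infinity is $\Theta_\infty=\sum m_i$, and by [MS]
$$\int K_\Sigma\,d\mu=2\pi\Big(\chi(\overline\Sigma)-\sum(m_i+1)\Big).$$
If the surface is orientable, this integral lies in $4\pi\mathbb Z$ [Wh]. By the monotonicity formula, every point has multiplicity at most $\Theta_\infty+\frac1{16\pi}\int|H|^2d\mu$ [KS04, Appendix].

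**(E3)** Let a properly embedded noncompact Willmore surface have $\int|A|^2d\mu<\infty$ and $\Theta_\infty=1$. Then its inversion about a point not on it closes up to a smooth Willmore surface [KS04, Lemma 4.1].

## 2 Blow-up of singularities

### 2.1 Existence and classification

**Lemma 2.1** (Gap). *A complete connected Willmore immersion in $\mathbb R^3$ with $\int|A^\circ|^2d\mu<8\pi$ is a plane or a round sphere.*

**Proof.** We use $K_\Sigma=\frac14|H|^2-\frac12|A^\circ|^2$. If the surface is closed, then
$$\int|A^\circ|^2d\mu=\tfrac12\int|H|^2d\mu-4\pi\chi .$$
By (E1) we get $\chi\ge1$. A projective plane is not embedded and would give at least $12\pi$. So the surface is a sphere with $\frac14\int|H|^2d\mu<8\pi$, and it is round.

If the surface is noncompact, the negative part of $K_\Sigma$ is integrable. By (E2), so are $K_\Sigma$ and $|H|^2$, and
$$8\pi>\int|A^\circ|^2d\mu=\tfrac12\int|H|^2d\mu+4\pi\Big(\sum(m_i+1)-\chi(\overline\Sigma)\Big).$$
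Hence there is exactly one end, and $(\overline\Sigma,m_1)$ is $(S^2,1)$, $(S^2,2)$ or $(\mathbb{RP}^2,1)$. The second case has total curvature $-2\pi$, which (E2) excludes.

In the other two cases $\Theta_\infty=1$ and $\int|H|^2d\mu<16\pi$, so the surface is properly embedded. It is therefore orientable, and $\overline\Sigma=S^2$. By (E3), its inversion is a smooth Willmore sphere with the same value of $\int|A^\circ|^2d\mu$. That sphere is round, so the surface is a plane. ∎

**Proposition 2.2** (Existence of a blow-up). *Let $\Lambda$ be unbounded along a $\sigma$-flow, with $T\le\infty$. Then there are $t_j\nearrow T$ such that either $f(\cdot,t_j)$ is asymptotically round, or rescalings of $f(\cdot,t_j)$ converge to a complete Willmore surface in $\mathbb R^3$ with*
$$8\pi\le\int|A^\circ|^2d\mu\le\liminf_j\mathcal W_\circ(t_j).$$

**Proof.** Choose $t_j\nearrow T$ with $\Lambda_j:=\Lambda(t_j)=\max_{[0,t_j]}\Lambda\to\infty$. The flows $f(\cdot,t_j+\Lambda_j^{-4}t)$ in $(M,\Lambda_j^2g)$ have $\Lambda\le1$ on $[-1,0]$. By (P1), all derivatives of their curvature are bounded on $[-\frac12,0]$.

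By (1.1), $\int_{-1}^0\|G\|^2dt\to0$ for the rescaled flows. The space and time derivatives of $G$ are bounded, so $G\to0$ uniformly at $t=0$.

Apply (P3) at points where $\Lambda$ is attained. The limit is a complete Willmore surface in $\mathbb R^3$ which is not a plane, and it satisfies the stated upper bound. If its energy is below $8\pi$, it is a round sphere by Lemma 2.1. The convergence is then global, so $f(\cdot,t_j)$ is asymptotically round. ∎

### 2.2 Persistence of roundness

**Lemma 2.3** (Persistence). *Let $f^j$ be $\sigma$-flows with asymptotically round initial data. Let $s_j<T_j$ satisfy $\sup_{[0,s_j]}(a+\mathcal W_\circ)\to0$. Then $r\Lambda<2$ on $[0,s_j]$ for large $j$, and $f^j(\cdot,s_j)$ is asymptotically round.*

**Proof.** Let $\tau_j\le s_j$ be maximal with $r\Lambda<2$ on $[0,\tau_j)$. It suffices to show that $f^j(\cdot,\tau_j)$ is asymptotically round, for then $r\Lambda\to\sqrt2$ at $\tau_j$, and so $\tau_j=s_j$. We may pass to subsequences.

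If $\tau_j\le r(0)^4$, rescale by $r(0)$ and use (P2), since the unit sphere is stationary in $\mathbb R^3$.

Now let $\tau_j>r(0)^4$. On $[0,\tau_j]$ we have $|G|\le Cr^{-3}$ and $|H|\le Cr^{-1}$, so (1.1) gives
$$|(r^4)'|\le C. \tag{2.1}$$
Thus $r(\tau_j)^4\le C\tau_j$, and $r\ge\frac12r(\tau_j)$ on an interval $[\tau_j-c\,r(\tau_j)^4,\tau_j]\subset[0,\tau_j]$.

Rescale by $r(\tau_j)$. By (P1) and (P3), the surfaces at time $\tau_j$ subconverge smoothly to a closed surface in $\mathbb R^3$ with area $4\pi$ and $A^\circ=0$. This is the unit sphere. ∎

**Corollary 2.4.** *If $a+\mathcal W_\circ\to0$ as $t\to T$, then the flow becomes round.*

**Proof.** Since $a\to0$, the curvature is unbounded. Proposition 2.2 gives an asymptotically round sequence of time slices. Apply Lemma 2.3 to the flows starting from these slices. ∎

## 3 Evolution of small spheres

Call an immersion *$\varepsilon$-round* if $r<\varepsilon$ and it has the graph representation of the Definition with $\|u\|_{C^5}<\varepsilon$. This is an open condition. Constants in this chapter depend only on the bounds for the geometry of $M$.

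### 3.1 Conformal normal coordinates

We use a low order version of the coordinates of Lee and Parker [LP]. In $g$-normal coordinates $y$ at $p$, put
$$w=\tfrac12P_{ij}(p)y^iy^j+\tfrac16D_kP_{ij}(p)y^iy^jy^k,\qquad \hat g=e^{2w}g .$$
From $\hat P=P-D^2w+dw\otimes dw-\frac12|dw|^2g$ we obtain
$$\hat P(p)=0,\qquad \hat D_k\hat P_{ij}(p)=\tfrac13\big(\varepsilon_{kil}Y_{lj}+\varepsilon_{kjl}Y_{li}\big)(p). \tag{3.1}$$
In dimension three, $\hat P$ determines the curvature $\hat R$. So in $\hat g$-normal coordinates $x$ at $p$,
$$\hat g_{ij}=\delta_{ij}+O(|x|^3),\qquad g_{ij}=\delta_{ij}+O(|x|^2). \tag{3.2}$$
These coordinates depend smoothly on $p$ and a frame at $p$, with uniform bounds.

If $M$ is locally conformally flat, we instead take the unique $w$ with $w(p)=0$ and $dw(p)=0$ for which $\hat g$ is flat. Uniform bounds follow by integrating the equation $\hat P=0$ along geodesics.

**Lemma 3.1** (Geodesic spheres). *The tracefree shape operator of the sphere $|x|=s$ with respect to $s^{-2}\hat g$ is $s^3\mathcal T+O(s^4)$, where*
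$$\int_{S^2}|\mathcal T|^2=\frac{2\pi}{45}|Y(p)|^2,\qquad \int_{S^2}\langle\mathcal T,\nabla^2u\rangle=0\quad\text{for all }u\in C^2(S^2).$$

**Proof.** Let $\hat R_\omega=\hat R(\cdot,\omega)\omega$. Since $\hat R(p)=0$, the Riccati equation $S'+S^2+\hat R_\omega=0$ gives
$$S=s^{-1}I-\tfrac14s^2\hat D_\omega\hat R_\omega+O(s^3).$$
On $\omega^\perp$, the tracefree parts of $\hat R_\omega$ and $\hat P$ agree. Let $J=\omega\times\cdot$, and let $Y^\circ$ be the tracefree part of $Y(p)$ restricted to $\omega^\perp$. Then (3.1) yields
$$\mathcal T=-\tfrac16\,Y^\circ(J\cdot,\cdot).$$

The map $Y\mapsto Y^\circ$ is an orthogonal projection of rank two in the irreducible five-dimensional representation of $SO(3)$. Hence the mean of $|Y^\circ|^2$ over $S^2$ is $\frac25|Y|^2$, which proves the first identity.

For the second, let $\phi(\omega)=Y(\omega,\omega)$. Then $2Y^\circ=(\nabla^2\phi)^\circ$, whose divergence is $\frac12d(\Delta+2)\phi$. So $\operatorname{div}\mathcal T$ is a rotated gradient, and $\operatorname{div}\operatorname{div}\mathcal T=0$. ∎

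### 3.2 Evolution of area and position

For a smooth function $\psi$ on $M$, let $m_\psi=a^{-1}\int_\Sigma\psi\circ f\,d\mu$.

**Proposition 3.2** (Area law). *There is $\varepsilon_0>0$ such that the following holds at any time at which a $\sigma$-flow is $\varepsilon_0$-round. With $\operatorname{Scal}$ and $Y$ evaluated at any point of the surface,*
$$a'=\frac{8\pi\sigma}{3}\operatorname{Scal}-\frac{|Y|^2}{30\pi}\,a^2+O\big(a\|G\|^2+a\|G\|+\sigma a^{1/2}+a^{5/2}\big), \tag{3.3}$$
$$\mathcal W_\circ\le C\big(a^2\|G\|^2+\sigma a^2+a^3\big). \tag{3.4}$$
*If $|D\psi|\le1$ and $|D^2\psi|\le1$, then*
$$|m_\psi'|\le Ch,\qquad h:=\|G\|^2+\|G\|+\sigma+a^{3/2}. \tag{3.5}$$
*If $\sigma=0$ and $M$ is locally conformally flat, the terms $a^{5/2}$, $a^3$ and $a^{3/2}$ can be omitted, and we omit the last from the definition of $h$.*

**Proof.**

*Step 1: centring.* We choose $p$ and $\rho$ so that, in the coordinates $x$ at $p$, the surface is
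$$x=\rho(1+u(\omega))\omega,\qquad u\perp\operatorname{span}\{1,\omega_1,\omega_2,\omega_3\}\ \text{ in }L^2(S^2).$$
To see that this is possible, consider the map sending $(p,\rho)$ to the projection of $u$ onto this span. After rescaling by $r$, it is $C^1$ close to the corresponding map for the euclidean unit sphere. That map vanishes at $(0,1)$ and is a local diffeomorphism there. The inverse function theorem gives $(p,\rho)$, with $\|u\|_{C^5}$ small and $\rho/r$ close to $1$.

We now use the coordinates $x/\rho$ and the metrics $\gamma=\rho^{-2}g$ and $\hat\gamma=\rho^{-2}\hat g$. By (3.2), $\gamma=\delta+O(\rho^2)$ and $\hat\gamma=\delta+O(\rho^3)$ in every $C^k(B_2)$. Let $\tilde G$ and $\tilde H$ be the gradient and the mean curvature with respect to $\gamma$. Then
$$N:=\|\tilde G\|_{L^2(\gamma)}=\rho^2\|G\|,\qquad \langle\tilde G,\tilde H\rangle_{L^2(\gamma)}=\rho^2a'. \tag{3.6}$$

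*Step 2: the gradient controls the shape.* Write $|u|_*=\|u\|_{W^{4,2}}$, which bounds $\|u\|_{C^2}$ up to a constant. The euclidean Willmore operator of the graph is
$$\mathbf W(u)=\Delta(\Delta+2)u+Q(u),\qquad \|Q(u)\|_{L^2}\le C\|u\|_{C^4}|u|_* .$$
Since $u$ is orthogonal to the kernel of $\Delta(\Delta+2)$, for small $\varepsilon_0$ we get
$$|u|_*\le C\|\mathbf W(u)\|_{L^2}. \tag{3.7}$$
By conformal invariance, $\operatorname{grad}_\gamma\mathcal W_\circ=e^{4w}\operatorname{grad}_{\hat\gamma}\mathcal W_\circ$. The gradient on the right differs from the euclidean one by $O(\rho^3)$. The $\gamma$-gradient of $\int K(T\Sigma)\,d\mu$ is $O(\rho^2)$. Hence
$$|u|_*\le C(N+\sigma\rho^2+\rho^3). \tag{3.8}$$

*Step 3: variation under dilations.* Let $\Phi(s)$ and $\Psi(s)$ be the values of $\mathcal W_\circ$ and $\int K(T\Sigma)\,d\mu$ on the surface $x=s(1+u)\omega$.

We compute $\Phi$ in the metric $\hat g$. Transfer $A^\circ$ to the round $S^2$ by the positive symmetric isometry between the induced and the round metric, and multiply by the square root of the area density. This gives a tensor $B(s,u)$ with $\Phi(s)=\int_{S^2}|B(s,u)|^2$.

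Pointwise, $B$ is a smooth function of the 2-jet of $u$ and the 1-jet of the rescaled metric. By (3.2), that metric equals $\delta$ plus $s^3$ times a smooth tensor. Therefore
$$B(s,u)=B(0,u)+s^3B_1(s,u)$$
with $B_1$ smooth. Linearizing at the sphere and using Lemma 3.1,
$$B(0,u)=-(\nabla^2u)^\circ+O(|u|_*^2),\qquad B_1(s,u)=\mathcal T+O(s+|u|_*).$$
In particular $\mathcal W_\circ\le C(|u|_*^2+\rho^6)$, and (3.8) gives (3.4).

Moreover $s\,\partial_sB=3s^3\mathcal T+O(s^4+s^3|u|_*)$. The cross term between $\mathcal T$ and $(\nabla^2u)^\circ$ vanishes by Lemma 3.1, so
$$\rho\,\Phi'(\rho)=\frac{4\pi}{15}|Y(p)|^2\rho^6+O\big(\rho^3|u|_*^2+\rho^4|u|_*+\rho^7\big). \tag{3.9}$$

Similarly, $\Psi(s)=s^2\Psi_1(s,u)$ with $\Psi_1$ smooth and
$$\Psi_1(0,0)=\int_{S^2}K_p(\omega^\perp)=\frac{2\pi}3\operatorname{Scal}(p).$$
Thus
$$\rho\,\Psi'(\rho)=\frac{4\pi}3\operatorname{Scal}(p)\,\rho^2+O\big(\rho^3+\rho^2|u|_*\big). \tag{3.10}$$

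*Step 4: the area.* Let $X=(1+u)\omega$ be the dilation field. Then
$$\langle\tilde G,X\rangle_{L^2(\gamma)}=\rho\,\Phi'(\rho)-\sigma\rho\,\Psi'(\rho),\qquad |\tilde H+2X|\le C(|u|_*+\rho^2).$$
Together with (3.6) and (3.8)–(3.10), this gives
$$\rho^2a'=\frac{8\pi\sigma}3\operatorname{Scal}(p)\,\rho^2-\frac{8\pi}{15}|Y(p)|^2\rho^6+O\big(N^2+\rho^2N+\sigma\rho^3+\rho^7\big).$$
Divide by $\rho^2$ and use $a=4\pi\rho^2(1+O(|u|_*+\rho^2))$ to obtain (3.3). Evaluating $\operatorname{Scal}$ and $Y$ at a point of the surface instead of $p$ changes the right side by $O(\sigma\rho+\rho^5)$.

*Step 5: the position.* We have
$$m_\psi'=-a^{-1}\int_\Sigma\langle G,Z\rangle\,d\mu,\qquad Z=D\psi-(\psi-m_\psi)H .$$
Let $b=D\psi(p)$, extended as a constant field in the coordinates $x$. Then $Z=b+2\langle b,\omega\rangle\omega+O(|u|_*+\rho)$. Up to this error, $Z$ and $3b$ have the same normal part.

Translate the surface in the coordinates $x/\rho$. This changes neither $B(0,u)$ nor $\Psi_1(0,u)$, so the derivative of $\mathcal W_\sigma$ is $O(\rho^3(|u|_*+\rho^3)+\sigma\rho^3)$. The integral $\int\langle G,b\rangle\,d\mu$ is $\rho^{-1}$ times this derivative. Hence
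$$|m_\psi'|\le C\big(|u|_*+\rho^3+\sigma\big)+C\|G\|\big(\rho^{-1}|u|_*+1\big),$$
and (3.8) gives (3.5).

Finally, let $\sigma=0$ and let $\hat g$ be flat. Then $B_1=0$ and $|u|_*\le CN$. Dilations and translations preserve the energy exactly, so the indicated terms do not arise. ∎

### 3.3 Trapping

**Lemma 3.3** (Trapping). *Let $f^j$ be $\sigma$-flows with asymptotically round initial data centred at $q_j$. Fix $\varepsilon\le\varepsilon_0$ and a small $\eta>0$. Let $[0,s_j)$ be the maximal interval on which $f^j$ is $\varepsilon$-round and contained in $B_\eta(q_j)$. Suppose that*
$$\sup_{[0,s_j)}a\to0,\qquad\int_0^{s_j}h\,dt\to0 .$$
*Then $s_j=T_j$ for large $j$, and $\sup_{[0,T_j)}\mathcal W_\circ\to0$. If, for such a $j$, we also have $a\to0$ as $t\to T_j$, then $f^j(\Sigma,t)$ converges to a point.*

**Proof.** On $[0,s_j)$ we have $\mathcal W_\circ\le\mathcal W_\sigma(0)+Ca\to0$. Suppose $s_j<T_j$ along a subsequence. Then $f^j(\cdot,s_j)$ is asymptotically round by Lemma 2.3.

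Take a cutoff function $\psi$ equal to $1$ on $B_{\eta/4}(q_j)$, supported in $B_{\eta/2}(q_j)$, with $C^2$ norm at most $C(\eta)$. By (3.5), $m_\psi(s_j)\to1$. So the surface at time $s_j$ meets $B_{\eta/2}(q_j)$, and its diameter tends to zero. Both conditions defining $s_j$ therefore persist beyond $s_j$, a contradiction.

For the last claim, (3.5) shows that $m_\psi(t)$ has a limit for every $\psi\in C_c^\infty(M)$. The surfaces stay in a compact set and their diameters tend to zero, so they converge to a point. ∎

## 4 Global existence and asymptotics

### 4.1 Finite time

**Proof of Theorem 2.** By (P2) and Proposition 2.2, either (a) holds or $f(\cdot,t_j)$ is asymptotically round for some $t_j\nearrow T$. Assume the latter.

While the flow is $\varepsilon_0$-round, (3.3) and (3.5) give $|a'|+h\le C(1+\|G\|^2)$. By (1.1), the integral of the right side over $[t_j,T)$ tends to zero. So Lemma 3.3 applies to the flows $f(\cdot,t_j+t)$. It follows that $f$ is $\varepsilon_0$-round for all $t$ near $T$, that $a+\mathcal W_\circ\to0$, and that the surfaces converge to a point $p$. By Corollary 2.4 this point is round.

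If $\sigma=0$, then (3.3) gives
$$|(\log a)'|\le C(1+\|G\|^2).$$
The right side is integrable up to $T$, which contradicts $a\to0$. Hence $\sigma>0$.

Put $\kappa=-\frac{8\pi\sigma}3\operatorname{Scal}(p)$. Near $T$, (3.3) reads
$$a'=-\kappa+o(1)+\beta(t)\,a,\qquad\beta\in L^1 .$$
Multiply by $\exp\int_t^T\beta$ and integrate up to $T$. This yields $a(t)=(\kappa+o(1))(T-t)$, which is (b).

For the converse, let $\sigma>0$ and $\operatorname{Scal}(p)<0$, and take asymptotically round initial data with $q_j\to p$. For small $\varepsilon$ and $\eta$, (3.3) gives
$$a'\le-c+C\|G\|^2a\qquad\text{on }[0,s_j).$$
By (1.1) and Gronwall's inequality, $a\le Ca(0)$ and $s_j\le Ca(0)$. Consequently
$$\int_0^{s_j}\|G\|^2dt\le\mathcal W_\sigma(0)+C\sup a\to0 .$$
Lemma 3.3 now shows that $T_j=s_j<\infty$ and $\sup\mathcal W_\circ<8\pi$ for large $j$. So alternative (b) holds. ∎

### 4.2 Infinite time

**Proof of Theorem 1.** If $f_0$ is critical, there is nothing to prove. Otherwise $\mathcal W_\circ$ drops below $8\pi$ immediately. Both alternatives of Theorem 2 are then excluded, so $T=\infty$. Now let $M$ be closed.

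*Case 1: $\Lambda$ is bounded.* As in Proposition 2.2, $\sup|G|\to0$ as $t\to\infty$. If $\liminf a<\infty$, then (P3) gives (a).

Suppose $a(t_j)\to\infty$ along some sequence. Intrinsic balls of a given radius have bounded area. So for some $R_j\to\infty$ and $n_j\to\infty$, the surface at time $t_j$ contains $n_j$ disjoint intrinsic balls of radius $R_j$. One of them has $\int|A^\circ|^2d\mu\le8\pi/n_j$. The limit based at its centre is complete, noncompact and totally umbilic. In particular, (c) holds if $a\to\infty$.

*Case 2: $\Lambda$ is unbounded.* By Proposition 2.2, some sequence $f(\cdot,t_j)$ is asymptotically round, and so $\mathcal W_\circ\to0$. If $a\to0$, then Corollary 2.4 gives (b).

Otherwise, for small $\delta>0$, let $s_j(\delta)$ be the first time after $t_j$ with $a=\delta$. For some $\delta$, we have $r\Lambda<2$ on $[t_j,s_j(\delta)]$ for infinitely many $j$. If not, a diagonal sequence with $\delta\to0$ would contradict Lemma 2.3.

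By (2.1), $\Lambda$ is then uniformly bounded on an interval of fixed length ending at $s_j(\delta)$. By (P1) and (P3), the surfaces at these times subconverge to a closed totally umbilic surface. This gives (a). ∎

**Lemma 4.1** (Convergence). *Let a $0$-flow have bounded $\Lambda$ and $a$, and suppose $\mathcal W_\circ\le C\|G\|^2$ for large $t$. Then it converges smoothly to a totally umbilic immersion.*

**Proof.** By (1.1), $\mathcal W_\circ$ decays exponentially. By (P1) and interpolation, so does every $C^k$ norm of $A^\circ$. Since $\mathcal W_\circ$ is quadratic in $A^\circ$, each term of $G$ contains $A^\circ$ or one of its derivatives. So every $C^k$ norm of $\partial_tf$ decays exponentially, and $f$ converges. ∎

**Proof of Theorem 3.** Take asymptotically round initial data with $q_j\to p$. By Theorem 1, $T_j=\infty$ for large $j$. Write $U=\mathcal W_\circ$, and let $s_j$ be as in Lemma 3.3.

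(i) For small $\varepsilon$ and $\eta$, (3.3) and Young's inequality give $a'\le-ca^2+C_1\|G\|^2$ on $[0,s_j)$. So $z=a+(C_1+1)U$ satisfies
$$z'\le-ca^2-\|G\|^2. \tag{4.1}$$
In particular the flow is never stationary, and $U>0$. By (3.4) and Young's inequality,
$$z^2+U^{2/3}\le C\big(a^2+\|G\|^2\big)\le-Cz'.$$
This yields
$$z(t)\le\big(z(0)^{-1}+c't\big)^{-1},\qquad\int_0^{s_j}U^{2/3}dt\le Cz(0).$$
We also have
$$\|G\|\le U^{-2/3}\|G\|^2+U^{2/3}=-3\big(U^{1/3}\big)'+U^{2/3}.$$
Together these give
$$\int_0^{s_j}h\,dt\le C\big(z(0)^{1/2}+U(0)^{1/3}\big)\to0 .$$
By Lemma 3.3, $s_j=\infty$ for large $j$. For such $j$ we have $z\to0$ as $t\to\infty$. By Lemma 3.3 and Corollary 2.4, the flow shrinks to a round point $q$, and $Y(q)\neq0$ by the choice of $\eta$.

Since $\|G\|^2+\|G\|$ is integrable, (3.3) becomes
$$\Big(\frac1a\Big)'=\frac{|Y(q)|^2}{30\pi}+o(1)+\frac{\beta(t)}a,\qquad\beta\in L^1(0,\infty).$$
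Multiplying by $\exp\int_t^\infty\beta$ and integrating gives $1/(t\,a)\to|Y(q)|^2/30\pi$.

(ii) Now $U\le C\|G\|^2$ on $[0,s_j)$. Hence $\|G\|\le-C(\sqrt U)'$ while $U>0$, and the flow is stationary if $U=0$. It follows that
$$\int_0^{s_j}h\,dt\le C\sqrt{U(0)}\to0 .$$
By (3.3), $|(\log a)'|\le Ch$. So $a(t)/a(0)\to1$ uniformly on $[0,s_j)$ as $j\to\infty$.

For large $j$, Lemmas 3.3 and 2.3 give $s_j=\infty$ and $r\Lambda<2$. Thus $\Lambda$ is bounded, and Lemma 4.1 applies. ∎

### 4.3 Proof of Corollary 4

(i) By Lemma A.1, a residual set of metrics admits no totally umbilic surface and has $Y\ne0$ everywhere. If $\Lambda$ is bounded, Case 1 in the proof of Theorem 1 shows that the area is bounded and that the flow subconverges. If $\Lambda$ is unbounded, some sequence of time slices is asymptotically round, and Theorem 3(i) applies.

(ii) Suppose $M$ is not conformal to the round sphere. By Kuiper's theorem [Ku] it is not locally conformally flat, so $Y(p)\neq0$ for some $p$. Small geodesic spheres about $p$ have arbitrarily small energy, and they collapse by Theorem 3(i).

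Now let $g$ be conformal to the round metric. If $f_0$ is critical, it is round by (E1). Otherwise $\mathcal W_\circ<8\pi$ for $t>0$.

The area in the round metric is at most $\frac12\mathcal W_\circ+4\pi$, so $a$ is bounded. The curvature is bounded as well. Otherwise Proposition 2.2 would give asymptotically round time slices, with areas tending to zero, and Theorem 3(ii) would force convergence to a sphere of positive area.

So every sequence $t_j\to\infty$ has a subsequence along which the flow converges to a Willmore sphere, which is round by (E1). Choose a conformal chart in which this limit is the unit sphere. After centring, (3.7) gives $\mathcal W_\circ\le C\|G\|^2$ along the subsequence. As the sequence was arbitrary, this holds for all large $t$ with one constant. Lemma 4.1 gives convergence.

(iii) In $\mathbb H^3$ we have $\mathcal W_\sigma=\mathcal W_\circ+\sigma a$. The function $\varphi=\cosh d(p,\cdot)$ satisfies $D^2\varphi=\varphi g$, so $D\varphi$ is a conformal field. The first variation of $\mathcal W_\sigma$ along it is $2\sigma\int\varphi\,d\mu>0$. Hence there are no closed critical points. It follows that $\limsup_{t\to T}\mathcal W_\circ<8\pi$, and clearly $a\le8\pi/\sigma$.

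Suppose $T=\infty$. If $\Lambda$ is bounded, the flow subconverges modulo isometries to a closed critical point, which is impossible. If $\Lambda$ is unbounded, some sequence of time slices is asymptotically round. After moving these slices to a fixed point by isometries, the converse part of Theorem 2 gives $T<\infty$, again a contradiction.

So $T<\infty$, and Theorem 2(b) holds with $\operatorname{Scal}=-6$. ∎

## Appendix

**Lemma A.1** (Generic metrics). *On a closed three-manifold, a residual set of smooth metrics has nowhere vanishing Cotton–York tensor and admits no totally umbilic surface, even locally.*

**Proof.** By Thom's transversality theorem, the jets of a generic metric avoid any submanifold of codimension greater than three in the jet bundle.

The tensor $Y$ is affine in the third derivatives of $g$. Its linear part is a nonzero $SO(3)$-equivariant map into the irreducible space of tracefree symmetric tensors, so it is onto. Thus $\{Y=0\}$ has codimension five.

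At a point of a totally umbilic surface, the 5-jet of $A^\circ$ vanishes. In coordinates, this imposes $2\cdot21=42$ algebraic conditions on the 6-jet of $g$ and the 7-jet of the surface.

For a fixed surface these conditions are independent. To see this, choose coordinates in which the surface is $\{x^3=0\}$, and add $x^3k_{\alpha\beta}(x^1,x^2)\,dx^\alpha dx^\beta$ to $g$, where $\alpha,\beta\in\{1,2\}$. This preserves the induced metric. Along the surface it changes $\Gamma^3_{\alpha\beta}$, a nonzero multiple of the second fundamental form, by $-\frac12g^{33}k_{\alpha\beta}$.

The 7-jets of surfaces through a point form a manifold of dimension $35$. The 6-jets of metrics that admit a totally umbilic surface therefore lie in a semialgebraic set of codimension at least $7$. Apply transversality to its strata in each of finitely many charts. ∎
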